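\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\tK}{\widetilde{K}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Int}{int}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title[Essential loops]{Essential loops in connectedness loci of polynomials}
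\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The connectedness locus of complex polynomials of degree $d$ is cell-like, so its \v{C}ech cohomology is that of a point. We prove that for every $d\geq 3$ it is nevertheless not simply connected, and hence not contractible. Its first singular homology group has infinite rank, and essential loops occur in every neighborhood of a suitable parabolic polynomial. The obstruction comes from parabolic implosion: a surface spanning one of these loops would have to contain a polynomial with an escaping critical point.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In \cite{BH}, Branner and Hubbard investigated the global topology of the space of cubic polynomials. Let $\cP_d\cong\C^{d-1}$ be the space of monic centered polynomials of degree $d$. The \emph{connectedness locus} $\cC_d\subset\cP_d$ is the compact set of polynomials whose critical orbits are all bounded. For $d=2$, it is the Mandelbrot set $\cM$. Branner and Hubbard proved that $\cC_3$ is \emph{cell-like}; i.e. it can be contracted to a point inside each of its neighborhoods. Lavaurs extended this to all degrees \cite{La} (see also \cite{DP}).

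These theorems leave open whether $\cC_d$ can be contracted inside itself. For $d=2$, this would follow from the conjectured local connectivity of $\cM$. The cubic locus is not locally connected \cite{La}, but this does not decide the matter, since a comb is contractible without being locally connected. Milnor suggested that the cubic locus may not even be path connected \cite{M1}. Results of this kind have been obtained in real-analytic families, most notably by Hubbard and Schleicher for the multicorns \cite{HS} (see also \cite{IM}). However, an obstruction in a real slice says nothing about paths or disks that are allowed to leave the slice. To our knowledge, no homotopy or singular homology group of $\cC_d$ was known to differ from that of a point, in any degree.

Our main theorem settles the question of contractibility for all $d\geq3$.

\begin{theorem}[Essential Loops in $\cC_d$]\label{main}
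For each $d\geq 3$, there is a polynomial $f_0\in\cC_d$ with the following property. Every neighborhood of $f_0$ in $\cC_d$ contains infinitely many loops whose classes in the singular homology group $H_1(\cC_d;\Z)$ are linearly independent.
\end{theorem}

A cell-like set with the homotopy type of a CW complex is contractible, so we obtain the following.

\begin{corollary}[Non-contractibility]
For $d\geq3$, the connectedness locus $\cC_d$ is not contractible. It is neither simply connected nor semi-locally simply connected, and it does not have the homotopy type of a CW complex.
\end{corollary}

Milnor's question on path connectivity is not answered here.

The method is adapted from the work of Lodge and Mukherjee on invisible Tricorn components \cite{LM}. They used the fact that a connected set of parameters approaching a parabolic arc carries the critical orbit around the repelling Ecalle cylinder infinitely often, while an antiholomorphic symmetry keeps its height fixed. An obstacle in the cylinder thus becomes an obstacle in the parameter plane.

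In $\cP_d$ there is no such symmetry. What the passage through the parabolic gate does preserve is the difference $w$ between the Fatou coordinates of two critical orbits. We arrange that the first orbit has to run through certain cut points $\sigma$ of the Julia set in the cylinder. The second one then runs through the points $\sigma+w$, and the approach is blocked if one of these escapes. A path can evade this obstacle by moving the second critical point out of the parabolic basin. A surface with a suitable boundary cannot, because it is forced to contain maps for which $w$ is close to the difference $\sigma_2-\sigma_1$ of two prescribed cut points. It therefore suffices to find three cut points such that $\sigma_3+\sigma_2-\sigma_1$ escapes.

Several other ingredients have precedents. Implosion with two critical orbits in one parabolic basin goes back to Lavaurs \cite{La}. It was used by Komori and Nakane for stretching rays \cite{KN}, and by Inou for straightening maps \cite{In}. The principle that a bent tree in the Ecalle cylinder causes oscillation in parameter space comes from \cite{HS}. Our walls are higher-dimensional versions of the separations used by Tan Lei near primitive roots in $\cM$ \cite{Tan}, and two sides of our loops run in parameter-space copies of Julia sets, as in \cite{BuH}. In a related direction, Wang recently showed that the bundle of filled Julia sets over $\cM$ fails to be locally connected over a primitive parabolic parameter \cite{Wa}.

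The paper has two parts. Part \ref{part_one} concerns the single polynomial $f_0$. We construct it in Section \ref{sec_base}, and find the three cut points in Section \ref{sec_cylinder}. Part \ref{part_two} concerns its perturbations. In Section \ref{sec_walls}, we recall the parabolic implosion theorem and use it to turn the cut points into walls that locally separate $\cC_d$. The loops are built in Section \ref{sec_loops}, and Theorem \ref{main} is proved in Section \ref{sec_proof}.

\part{The dynamical plane}\label{part_one}

Fix $d\geq 3$. The filled Julia set of a polynomial $g$ is denoted by $K_g$. A point \emph{escapes} if it is not in $K_g$.

\section{Constructing the base polynomial}\label{sec_base}

\subsection{A quadratic model}

Let $Q_c(x)=x^2+c$. The parameter rays at angles $1/5$ and $4/15$ land together at the root $c_0$ of a primitive hyperbolic component of $\cM$ of period four. This parameter lies in the $1/3$-limb, so it is not real. We need two known facts about it.

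\begin{theorem}[The Parameter $c_0$]\label{known}
\mbox{}
\begin{enumerate}
\item The set $\cM\setminus\{c_0\}$ has exactly two components. One contains $0$, and the other contains the hyperbolic component with root $c_0$ \cite{Tan,Sch}.
\item There is an arc in $\cM$ from $0$ to $c_0$ \cite{BD}.
\end{enumerate}
\end{theorem}

The arc constructed in \cite{BD} joins $0$ to the landing point of the parameter ray at angle $1/4$. It passes through $c_0$ because $1/5<1/4<4/15$.

Put $Q=Q_{c_0}$. In its dynamical plane, let $y$ be the parabolic point where the rays at angles $1/5$ and $4/15$ land, and let $y_2,y_3,y_4$ be its successive images. Let $\alpha$ be the fixed point where the rays at angles $1/7,2/7,4/7$ land. Let $q$ be the landing point of the ray at angle $1/4$; it is a pre-image of the other repelling fixed point. Note that $y$ separates $\alpha$ from $q$ in $K_Q$.

For Julia points $e,e'$, we write $[e,e']$ for the set consisting of $e$, $e'$, and all Julia points that separate them in $K_Q$. We call $S=[\alpha,y]$ the \emph{spine}.

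\begin{lemma}[Dynamics of the Spine]\label{spine}
The map $Q$ sends $[\alpha,y_4]$ homeomorphically onto $S$, and there are points $y_*,a_*\in S\setminus\{\alpha,y\}$ with the following properties.
\begin{enumerate}
\item $Q^{\circ 4}:[a_*,y]\to S$ is a homeomorphism, and all orbits of its inverse converge to $y$.
\item $Q^{\circ 3}:[\alpha,y_*]\to S$ is a homeomorphism sending $y_*$ to $y$, and all orbits of its inverse converge to $\alpha$.
\item $Q^{\circ 3}$ sends $a_*$ to $\alpha$, and maps a neighborhood of $a_*$ in $S$ homeomorphically onto a neighborhood of $\alpha$ in $S\cup[\alpha,y_4]$.
\end{enumerate}
Moreover, any two points of $K_Q$ are joined by an arc in $K_Q$ that meets $\Int K_Q$.
\end{lemma}

\begin{proof}
The set $K_Q$ is locally connected, and its rays land in the same pattern as for the center of the hyperbolic component \cite{DH1}. So we can read the statements off the Hubbard tree of the center, which is a tripod with branch point $\alpha$. The maps
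\[
[\alpha,y_4]\xrightarrow{Q}[\alpha,y]\xrightarrow{Q}[\alpha,y_2]\xrightarrow{Q}[\alpha,y_3]
\]
are homeomorphisms. The last set contains $y_4,-y_4,-\alpha$ in this order, with the critical Fatou component lying between $y_4$ and $-y_4$. The map $Q$ sends $[-y_4,-\alpha]$ onto $S$, and $[-\alpha,y_3]$ onto $[\alpha,y_4]$. Defining $y_*,a_*\in S$ by $Q^{\circ2}(y_*)=y_4$ and $Q^{\circ2}(a_*)=-\alpha$ gives the mapping properties.

The angles of the points of $S\setminus\{\alpha\}$ lie in $[1/7,1/5]\cup[4/15,2/7]$. The inverse map in (1) contracts these two intervals by $1/16$ towards $1/5$ and $4/15$. The inverse map in (2) contracts them by $1/8$ towards $1/7$ and $2/7$. This gives the convergence.

For the last statement, take a regulated arc for the center. If it were contained in the Julia set, then every iterate would be injective on it. Its points would then all have the same itinerary, which is impossible since the center is expanding on its Julia set.
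\end{proof}

\subsection{A copy of the model in degree $d$}

Consider the polynomials
\[
P_{\lambda,z}(x)=\lambda x(1+x)^{d-1}+z,\qquad \lambda\neq 0.
\]
They have a simple critical point $\omega=-1/d$, and a critical point $\nu=-1$ of multiplicity $d-2$ with critical value $z$. When $z=0$, the point $\nu$ maps to the fixed point $p=0$, whose multiplier is $\lambda$ (this subfamily was studied in \cite{BF}).

\begin{proposition}[The Base Polynomial]\label{base}
There are $r\geq1$, $\delta>0$, and a simply connected domain of parameters $\lambda$ in $\{|\lambda|>1\}$, such that for these $\lambda$ and $|z|<\delta$, the maps $P_{\lambda,z}^{\circ r}$ restrict to a holomorphic family of quadratic-like maps around $\omega$ with the following properties.
\begin{enumerate}
\item For each $c\in\cM$ and each $z$, exactly one member $g_{c,z}=P_{\lambda(c,z),z}$ has its restriction hybrid equivalent to $Q_c$. The map $(c,z)\mapsto g_{c,z}$ is a homeomorphism onto its image, and is holomorphic in $z$.
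\item For $f_0:=g_{c_0,0}$, both fixed points of the restriction have non-real multipliers, and its filled Julia set contains no critical value of $f_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
In the family $P_{\lambda,0}$, the orbit of $\omega$ is bounded for small $\lambda$ and unbounded for large $\lambda$. By Montel's theorem, there is a parameter $\lambda_*$ at which it lands non-persistently on a repelling cycle of period at least three. This orbit avoids $\nu$, and $\omega$ is not in the postcritical set. Both critical points are strictly pre-periodic, so all cycles are repelling and $|\lambda_*|>1$.

We now use McMullen's theorem on Misiurewicz bifurcations \cite[\S 3]{Mc}. For every $\epsilon>0$, it provides an integer $r$, a parametrization $\lambda=\lambda(\xi)$, and an affine rescaling of the variable around $\omega$, after which
\[
\bigl|P_{\lambda(\xi),0}^{\circ r}(x)-(x^2+\xi)\bigr|<\epsilon\qquad\text{for } |x|,|\xi|\leq 20.
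\]
The corresponding original points and parameters can be taken arbitrarily close to $\omega$ and $\lambda_*$. The inequality persists for small $z$.

For small $\epsilon$ and each fixed small $z$, these maps form a Mandelbrot-like family. Its straightening map $\chi$ is a homeomorphism from its connectedness locus onto $\cM$, and tends to the identity as $\epsilon\to0$ (see \cite[Chapter IV]{DH2} and \cite[\S 4]{Mc}). In any holomorphic family of quadratic-like maps, $\chi$ is continuous on the connectedness locus and its fibers are analytic sets \cite[Chapter II]{DH2}. Hence $(\xi,z)\mapsto(\chi,z)$ is a proper continuous bijection from the connectedness locus onto $\cM\times\{|z|<\delta\}$, and the fibers of $\chi$ are holomorphic graphs over $z$. This proves (1).

A fixed point of $Q_c$ with multiplier $\rho$ satisfies $c=\rho/2-\rho^2/4$. So both fixed points of $Q$ have non-real multipliers, and this persists for small $\epsilon$. The last assertion holds because $\omega$ is not a critical value of $P_{\lambda_*,0}$.
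\end{proof}

After an affine conjugacy depending holomorphically on $\lambda$, we regard these polynomials as elements of $\cP_d$. Put $K=K_{f_0}$. It is connected, and it is locally connected because $f_0$ is geometrically finite \cite{TY}.

Let $R$ be the quadratic-like restriction of $f_0^{\circ r}$, and let $K'$ be its filled Julia set. We use the hybrid conjugacy to transport $\alpha,y,q,S$ and the other objects of Lemma \ref{spine} to $K'$, without changing their names. Since $\partial K'\subset\partial K$, the components of $\Int K'$ are Fatou components of $f_0$.

\begin{lemma}[Cut Points and External Rays]\label{separation}
Let $a,e,e'\in\partial K'$. If $a$ separates $e$ from $e'$ in $K'$, then two external rays of $f_0$ landing at $a$ separate $e$ from $e'$.
\end{lemma}

\begin{proof}
Suppose that $e$ and $e'$ lie in the same component of $K\setminus\{a\}$. By local connectivity, they are joined by an arc in this component. The arc is not contained in $K'$, so it has a sub-arc $I$ that meets $K'$ exactly at its two endpoints. Join these endpoints by an arc in $K'$ that meets $\Int K'$. The resulting Jordan curve lies in $K$, so it lies in the closure of a single bounded Fatou component. As the curve meets $\Int K'$, this component is contained in $K'$. Hence $I\subset K'$, a contradiction.

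Now consider the closed set of angles of rays landing at $a$. Each complementary interval has connected image in $K\setminus\{a\}$ under the Carath\'eodory loop. So the angles of $e$ and $e'$ lie in different intervals.
\end{proof}

Let $h$ be the inverse branch of $f_0$ that fixes $p$, defined on a small round disk about $p$ on which it is a strict contraction. We will move the second critical value through the images under $h^{\circ k}$ of the following copy of $K'$.

\begin{lemma}[A Small Copy of $K'$]\label{copy}
There are a closed round disk $Y\not\ni p$ in the domain of $h$, and a univalent inverse branch $\iota$ of an iterate of $f_0$, defined on a neighborhood $\Omega$ of $K'$, such that
\begin{enumerate}
\item the sets $h^{\circ k}(Y)$, $k\geq0$, are pairwise disjoint, and
\item $\iota(\Omega)\Subset\Int Y$, and any two points of $\iota(\Omega)\setminus K$ can be joined by a path in $\Int Y\setminus K$.
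\end{enumerate}
\end{lemma}

\begin{proof}
Since $K$ is not an interval, almost every Julia point with respect to harmonic measure is the landing point of only one ray \cite{Zd}. Choose such a point $u\neq p$ in the domain of $h$, and a disk $Y$ centered at $u$ that is small enough for (1). The inverse B\"ottcher map extends continuously to $\C\setminus\D$, and $u$ has only one pre-image. Therefore, any two escaping points sufficiently close to $u$ can be joined in $\Int Y\setminus K$.

As $K'$ is full and contains no critical value, $f_0^{-1}(K')$ consists of $d$ disjoint univalent copies of $K'$. One of them is $f_0^{\circ(r-1)}(K')$. This copy contains every periodic point and every periodic Fatou component that meets $f_0^{-1}(K')$. Each point in the closure of the postcritical set is periodic or lies in a periodic Fatou component. So any other copy has a simply connected neighborhood disjoint from the postcritical set. All inverse branches of all iterates are defined on this neighborhood. Their images of compact subsets shrink to points, and accumulate everywhere on the Julia set. We choose a branch with image close to $u$.
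\end{proof}

\section{Cut points in the repelling Ecalle cylinder}\label{sec_cylinder}

The point $y$ is a fixed point of $G=f_0^{\circ 4r}$ with multiplier $1$ and one attracting petal. The inverse of a repelling Fatou coordinate extends to an entire function $\Psi$ with $\Psi(\zeta+1)=G(\Psi(\zeta))$. As $\re\zeta\to-\infty$, we have $\Psi(\zeta)\to y$, and $\zeta^2\Psi'(\zeta)$ tends to a non-zero limit. We choose the attracting and repelling petals so that they cover a punctured neighborhood of $y$ (see \cite[\S 10]{M2}). We work in the universal cover of the Ecalle cylinder, with the $\Z$-invariant closed set
\[
\tK=\Psi^{-1}(K).
\]

Finitely many rays land at $y$, and each is fixed by $G$ \cite[\S 18]{M2}. By Lemma~\ref{separation}, they separate $\alpha$ from $q$. Let $\cR^+$ and $\cR^-$ be the two rays bounding the sector that contains $\alpha$. Their tails lie in the repelling petal, so they lift to disjoint simple curves
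\[
\gamma^\pm:\R\to\C\setminus\tK,\qquad \gamma^\pm(t+1)=\gamma^\pm(t)+1.
\]
Let $B$ be the open band between these curves.

Let $S_\alpha$ be the set of iterated pre-images of $\alpha$ under $R$ in $S\setminus\{\alpha\}$, and put
\[
\Sigma=\{\sigma\in\C:\Psi(\sigma-j)\in S_\alpha\text{ for all large integers }j\}.
\]
For $\sigma\in\Sigma$, the orbits of the points $\Psi(\sigma-j)$ contain no critical point of $f_0$. In particular, $\Psi'(\sigma)\neq0$. If $e\in S\setminus\{y\}$, then pulling back along the orbit in Lemma~\ref{spine}(1) defines a local inverse of $\Psi$ near $e$. It sends the points of $S_\alpha$ near $e$ into $\Sigma$. We call it the \emph{spinal branch} of $\Psi^{-1}$ at $e$.

\begin{lemma}[Cross-cuts]\label{crosscut}
Every $\sigma\in\Sigma$ lies in $B$. There is a path $C$ from $\gamma^+$ to $\gamma^-$ such that $C\cap\tK=\{\sigma\}$, and $\Psi$ maps the part of $C$ near $\sigma$ into the closures of two external rays landing at $\Psi(\sigma)$.
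\end{lemma}

\begin{proof}
For large $j$, Lemma \ref{separation} gives two rays that land at $a_j=\Psi(\sigma-j)$ and separate $\alpha$ from $y$. Their angles $t_j^\pm$ lie in the interval of angles of the sector containing $\alpha$, on opposite sides of a fixed angle of $\alpha$. Since $a_j\to y$, any limit of these angles is an angle of $y$. Hence $t_j^\pm$ converge to the angles of $\cR^\pm$.

Start on $\cR^+$ at a small potential, follow the equipotential to the ray at angle $t_j^+$, and descend to $a_j$. Then ascend the ray at angle $t_j^-$, and follow the equipotential to $\cR^-$. For small potential and large $j$, this path is close to $y$, by continuity of the extended inverse B\"ottcher map. It avoids $y$ and the attracting petal, so it lies in the repelling petal. Lift it by the Fatou coordinate and translate by $j$. The resulting path meets $\gamma^+\cup\gamma^-$ only at its endpoints, so its interior lies in $B$.
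\end{proof}

The next lemma is the only place where we use that $c_0$ is not real.

\begin{lemma}[An Escaping Fourth Vertex]\label{vertex}
There are $\sigma_1,\sigma_2,\sigma_3\in\Sigma$ such that $w:=\sigma_2-\sigma_1$ satisfies $|w|<1/2$ and $\sigma_3+w\notin\tK$.
\end{lemma}

\begin{proof}
We first find small copies of $\tK$ inside itself. Compose $\Psi$ with the branch of $R^{-3}$ sending $y$ to $y_*$, and then with the spinal branch of $\Psi^{-1}$ at $y_*$. This gives a holomorphic map $\Xi$ on a left half-plane such that $\Xi(\zeta)\in\tK$ if and only if $\zeta\in\tK$. Fix $\sigma\in\Sigma$. By Lemma \ref{spine}(2), $s_j:=\Xi(\sigma-j)$ lies in $\Sigma$ for large $j$. Since $\zeta^2\Xi'(\zeta)$ has a limit $\kappa\neq0$, we have
\begin{equation}\label{zoom}
j^2\bigl(\Xi(\sigma-j+u)-s_j\bigr)\longrightarrow\kappa u\qquad (j\to\infty),
\end{equation}
locally uniformly for $u\in\C$.

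Next we find small differences in two directions. By Lemma \ref{spine}(2), there are points $e_l\in S_\alpha$ converging to $\alpha$. Let $e_l'\in[\alpha,y_4]$ satisfy $R(e_l')=e_l$. Then
\[
\frac{e_l-\alpha}{e_l'-\alpha}\longrightarrow R'(\alpha)\notin\R.
\]
Pull both sequences back to $a_*$ using Lemma \ref{spine}(3), and apply the spinal branch of $\Psi^{-1}$ at $a_*$. We get two sequences in $\Sigma$ converging to a point $\sigma_1\in\Sigma$, and the ratio of their displacements from $\sigma_1$ has a non-real limit. A subsequence of one of them therefore has the form $\sigma_1+w_l$, where
\[
w_l\to0,\qquad w_l/|w_l|\to\mu,\qquad \mu/\kappa\notin\R.
\]

The half-line $\{\sigma+t\mu/\kappa:t\geq0\}$ starts in $B$ and is not horizontal. So it meets $\gamma^+\cup\gamma^-$ for some $t>0$. For this $t$, let $j_l$ be the integer part of $(t/|w_l|)^{1/2}$. Then $j_l^2w_l\to t\mu$. By \eqref{zoom} and Hurwitz's theorem, there are $u_l\to t\mu/\kappa$ with
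\[
\Xi(\sigma-j_l+u_l)=s_{j_l}+w_l .
\]
For large $l$ we have $\sigma+u_l\notin\tK$, and hence $s_{j_l}+w_l\notin\tK$. Take $\sigma_2=\sigma_1+w_l$ and $\sigma_3=s_{j_l}$.
\end{proof}

We fix these three points, together with cross-cuts $C_1,C_2,C_3$ through them. Let $\Pi_i$ be the path that comes from $+\infty$ along $\gamma^+$, follows $C_i$, and returns to $+\infty$ along $\gamma^-$.

\part{The parameter space}\label{part_two}

For $g\in\cP_d$ near $f_0$, a subscript $g$ denotes the continuation of an object defined for $f_0$. This applies to the points $\omega_g,p_g,\alpha_g,q_g$ and the maps $G_g,R_g,h_g,\iota_g$ (we shrink $\Omega$ slightly). We work in a closed ball $N\subset\cP_d$ centered at $f_0$. All statements below hold whenever $N$ is sufficiently small. In particular, for $g\in N$, the sets $h_g^{\circ k}(Y)$ are pairwise disjoint, $\iota_g(\Omega)\subset\Int Y$, and $\Omega$ contains the filled Julia set of $R_g$.

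\section{Parabolic implosion and walls}\label{sec_walls}

\subsection{Perturbed Fatou coordinates}

For $g$ near $f_0$, the map $G_g$ has two fixed points near $y$, counted with multiplicity. Let $X$ be the analytic set of maps for which they coincide. Off $X$, their multipliers are $e^{2\pi i\theta}$ and $e^{2\pi i\theta'}$, where $\theta,\theta'$ are small and non-zero, and $1/\theta+1/\theta'$ is bounded. Let $\cU$ be the open set where one of these two numbers has argument in $(-\pi/4,\pi/4)$. We denote that number by $\theta(g)$.

Choose $L>2$ such that $\Pi_2\subset\{\re\zeta>\re\sigma_1-L+1\}$. Choose a small round disk $D\Subset\Omega$ about $y$ such that $\alpha,q\notin\overline{D}$, and the fourth iterate of $R$ is defined on a neighborhood of $\overline D$. We use the theorem of Douady, Lavaurs, and Shishikura in the following form (see \cite{Do,Sh1,Sh2}).

\begin{theorem}[Parabolic Implosion]\label{implosion}
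There is a large integer $m$ for which the following holds, with $v_g=R_g^{\circ m}(\omega_g)$. For $g\in\cU$ near $f_0$, there are a number $\tau(g)$ and a holomorphic function $\Psi_g$ on the half-plane $\{\re\zeta>\re\tau(g)-L\}$, both depending continuously on $g$, such that
\begin{enumerate}
\item $\Psi_g(\zeta+1)=G_g(\Psi_g(\zeta))$ and $\Psi_g(\tau(g))=v_g$,
\item $\tau(g)+1/\theta(g)$ is bounded,
\item $\Psi_g(\zeta)\in D$ whenever $\re\zeta<-m$, and
\item as $g\to f_0$, we have $\Psi_g\to\Psi$ uniformly on compact sets, and $\Psi_g(\tau(g)+\cdot)$ converges uniformly on $\D$ to a univalent map $\phi:\D\to D$.
\end{enumerate}
\end{theorem}

Here $\Psi_g$ is the inverse of the outgoing Fatou coordinate, extended by the dynamics, and $\tau(g)$ is the lifted phase. The point $v_{f_0}$ lies deep in the attracting petal at $y$, and $\phi$ is the inverse of the attracting Fatou coordinate that vanishes there.

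A compact set of escaping points of $f_0$ also escapes for all nearby maps. Applying this to $\Psi(\gamma^\pm([0,1]))$ and using (1) and (4), we get
\begin{equation}\label{banks}
\Psi_g(\zeta)\notin K_g\qquad\text{for all }\zeta\in\gamma^+\cup\gamma^-\text{ in the domain of }\Psi_g.
\end{equation}

The point $\Psi(\sigma_i)$ maps to a repelling cycle without passing through a critical point. Hence this point, together with the closed rays landing at it, moves continuously with $g$ \cite[Expos\'e VIII]{DH1}. Replace the part of $C_i$ near $\sigma_i$ by the lifts under $\Psi_g$ of the two perturbed rays, and attach them to the rest of $C_i$ by short segments. We obtain a path $C_i(g)$, with the same endpoints as $C_i$, through a point $\sigma_i(g)$. Both depend continuously on $g\in\cU\cap N$, and they converge to $C_i$ and $\sigma_i$ as $g\to f_0$. The point $\Psi_g(\sigma_i(g))$ is the continuation of $\Psi(\sigma_i)$, and
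\begin{equation}\label{cut}
C_i(g)\cap\Psi_g^{-1}(K_g)=\{\sigma_i(g)\}.
\end{equation}
Let $\Pi_i(g)$ be the path $\Pi_i$ with $C_i$ replaced by $C_i(g)$.

\subsection{The channel and its walls}

\begin{definition}[Channel and Walls]
The \emph{channel} is the set
\[
\cT=\{g\in\cC_d\cap N\cap\cU:\tau(g)\in B\}.
\]
Its \emph{walls} are the sets $W_{i,n}=\{g\in\cT:\tau(g)+n=\sigma_i(g)\}$, for $i\in\{1,3\}$ and $n\geq 0$.
\end{definition}

\begin{lemma}[The Channel is Open and Closed]\label{channel}
The set $\cT$ is open and closed in $(\cC_d\cap N)\setminus X$. Along a sequence in $\cT$, we have $\re\tau\to-\infty$ if and only if the distance to $X$ tends to $0$.
\end{lemma}

\begin{proof}
Openness is clear. On $\cT$, the function $\im(1/\theta)$ is bounded independently of $N$, while $\theta$ is small. So $\arg\theta$ is close to $0$, and any limit point $g\notin X$ of $\cT$ belongs to $\cU$. It satisfies $\tau(g)\in\overline B$. Since $\Psi_g(\tau(g))=v_g\in K_g$, it follows from \eqref{banks} that $\tau(g)\in B$. The second statement follows from Theorem \ref{implosion}(2), since both conditions are equivalent to $\theta\to0$.
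\end{proof}

\begin{lemma}[Walls Separate the Channel]\label{walls}
For each wall $W_{i,n}$, there is a continuous function $\psi_{i,n}:\cT\to\R$ such that
\begin{enumerate}
\item its zero set is $W_{i,n}$,
\item the set $\{\psi_{i,n}\leq0\}$ is compact, and
\item on any given compact subset of $\cT$, we have $\psi_{i,n}<0$ for all large $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g\in\cT$ and $\zeta=\tau(g)+n$. Then $\zeta\in B$ and $\Psi_g(\zeta)=G_g^{\circ n}(v_g)\in K_g$. By \eqref{cut}, $\zeta$ lies on $\Pi_i(g)$ only if $\zeta=\sigma_i(g)$. Otherwise $\Pi_i(g)$ has an integer winding number $j$ about $\zeta$, because both of its ends go to $+\infty$ in a horizontal strip. This number is locally constant in $g$. Put
\[
\psi_{i,n}(g)=(-1)^j\,|\zeta-\sigma_i(g)|,
\]
and extend by zero on the wall. This is a continuous function satisfying (1).

There is a constant $L'$ such that $j=0$ if $\re\zeta<-L'$, and $j=\pm1$ if $\re\zeta>L'$. The first fact and Lemma \ref{channel} give (2). The second fact gives (3).
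\end{proof}

\subsection{Dynamics on the walls}

We now compare the two families of walls. A fixed open set in the dynamical plane contains a cut point of the Julia set on one family, and escapes entirely on the other.

\begin{lemma}[Cut Points Versus Escaping Points]\label{two_walls}
There are an open set $O\subset D$ and a compact set $O'\subset O$ such that the following holds for all $n$.
\begin{enumerate}
\item If $g\in W_{3,n}$, then $O\cap K_g=\emptyset$.
\item If $g\in W_{1,n}$, then there are a point $b_g\in O'$ and a closed curve $\Lambda_g\subset Y$, both depending continuously on $g\in W_{1,n}$, with $\Lambda_g\cap K_g=\{\iota_g(b_g)\}$.
\item The winding number of $\Lambda_g$ is odd about one of the points $\iota_g(\alpha_g)$, $\iota_g(q_g)$, and even about the other. Which one is odd does not depend on $g$ or $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{vertex}, there is $\epsilon\in(0,1/8)$ such that the closed disk of radius $4\epsilon$ about $\sigma_3+w$ misses $\tK$. Put
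\[
O=\phi(\{|u-w|<2\epsilon\}),\qquad O'=\phi(\{|u-w|\leq\epsilon\}).
\]

1) By Theorem \ref{implosion}(4), each point of $O$ has the form $\Psi_g(\tau(g)+u)$ with $|u-w|<3\epsilon$. Its image under $G_g^{\circ n}$ is $\Psi_g(\sigma_3(g)+u)$, which escapes when $N$ is small.

2) Put
\[
b_g=\Psi_g(\sigma_2(g)-n)=\Psi_g\bigl(\tau(g)+\sigma_2(g)-\sigma_1(g)\bigr).
\]
This point is close to $\phi(w)$, so it lies in $O'$.

Fix $t_0$ such that $\re\gamma^\pm(t)<-m$ and $\Psi(\gamma^\pm(t))\in D$ for all $t\leq t_0$. Since $N$ is small, $n$ is large whenever $W_{1,n}\neq\emptyset$. Consider the part of the translated path $\Pi_2(g)-n$ between $\gamma^+(t_0)$ and $\gamma^-(t_0)$. By the choice of $L$, it lies in the strip $\{\re\tau(g)-L<\re\zeta<-m\}$. So $\Psi_g$ maps it to a path $\Gamma_g\subset D$. By \eqref{banks} and \eqref{cut}, this path meets $K_g$ only at $b_g$.

By Lemma \ref{copy}, the two points $\iota(\Psi(\gamma^\pm(t_0)))$ are joined by a path in $\Int Y\setminus K$. A neighborhood of this fixed path escapes for all $g\in N$. Attaching the path to $\iota_g(\Gamma_g)$ by two short segments gives $\Lambda_g$.

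3) Define a closed curve $\Lambda$ for $f_0$ in the same way, with $\Gamma_g$ replaced by the path in $D$ that descends along $\cR^+$ to $y$ and ascends along $\cR^-$. Then $\Lambda\cap K=\{\iota(y)\}$. An arc in $K'$ from $\alpha$ to $q$ crosses $\cR^+\cup\{y\}\cup\cR^-$ exactly once, at $y$. Its image under $\iota$ therefore crosses $\Lambda$ exactly once, and the winding numbers of $\Lambda$ about $\iota(\alpha)$ and $\iota(q)$ differ by one. Since $D$ is a disk whose closure misses $\alpha$ and $q$, each $\Lambda_g$ is homotopic to $\Lambda$ outside fixed neighborhoods of these two points.
\end{proof}

\section{Constructing the loops}\label{sec_loops}

Each loop will run up the channel to $X$, move the second critical value across a copy of $K'$, and run back. We first check that the arc of Theorem \ref{known} does approach $f_0$ through the channel.

Note that $g_{c,0}\in\cC_d$ for all $c\in\cM$. For only finitely many $c$ does $Q_c^{\circ4}$ have a fixed point with multiplier $1$. Hence, for $(c,z)$ near $(c_0,0)$,
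\begin{equation}\label{onX}
g_{c,z}\in X\iff c=c_0.
\end{equation}

\begin{lemma}[An Arc in the Channel]\label{arc}
There are arbitrarily small arcs $A\subset\cM$, joining a Misiurewicz parameter $c_1$ to $c_0$, such that $g_{c,0}\in\cT\cap\Int N$ for all $c\in A\setminus\{c_0\}$.
\end{lemma}

\begin{proof}
We first show that $g_{c,0}\in\cT$ for some $c$ arbitrarily close to $c_0$. Write $f_0=P_{\lambda_0,0}$. In the family $P_{\lambda,0}$, the multiplier of a fixed point of $G_g$ near $y$ is a holomorphic function of $\sqrt{\lambda-\lambda_0}$. It is non-constant by \eqref{onX}. So we can choose $g$ in this family as a continuous function of $\theta=\theta(g)$, for small $\theta$ with $|\arg\theta|<\pi/4$, with $g\to f_0$ as $\theta\to0$. In the variable $\zeta=-1/\theta$, the equation $\tau(g)+n=\sigma_1(g)$ takes the form $\zeta=-n+F(\zeta)$, with $F$ continuous and bounded. By Brouwer's theorem, it has a solution $g_n$ for every large $n$, and $g_n\to f_0$.

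Fix a large integer $j$. For $g=g_n$, the $G_g$-orbit of $v_g$ stays in $D$ until it reaches $\Psi_g(\sigma_1(g)-j)$. This point is the continuation of a pre-periodic point of $R$ in $K'$. Hence, for large $n$, the critical orbit of $R_g$ never leaves the domain of $R_g$. Thus $g_n=g_{c,0}$ for some $c\in\cM$ close to $c_0$, and $g_n\in\cT$.

Let $V$ be a small open neighborhood of $c_0$ in $\cM$. Define $\eta(c)=1$ if $g_{c,0}\in\cT$, and $\eta(c)=0$ otherwise. By Lemma \ref{channel} and \eqref{onX}, $\eta$ is locally constant on $V\setminus\{c_0\}$. Since $\C\setminus\cM$ is connected, the Mayer--Vietoris sequence in \v{C}ech cohomology reads
\[
\check H^0(V)\oplus\check H^0(\cM\setminus\{c_0\})\to\check H^0(V\setminus\{c_0\})\to\check H^1(\cM)=0.
\]
So $\eta$ is the difference of a locally constant function on $V$ and one on $\cM\setminus\{c_0\}$. Consequently, near $c_0$, it is constant on each of the two components of $\cM\setminus\{c_0\}$.

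One of these components contains parameters tending to $c_0$ for which the cycle of period four is attracting with a positive real multiplier. Hybrid conjugacies preserve this multiplier, so the corresponding maps $g_{c,0}$ are not in $\cU$. Hence $\eta=0$ on this component near $c_0$. By the first part of the proof, $\eta=1$ near $c_0$ on the other component, which contains $0$.

Thus $c\mapsto g_{c,0}$ maps a terminal piece of the arc of Theorem \ref{known}, with $c_0$ removed, into $\cT$. By Lemma \ref{walls}, $\psi_{1,n}$ changes sign along any such piece for large $n$. At a zero, the critical point lands on a repelling cycle. We take this zero as $c_1$.
\end{proof}

Fix such an arc $A$, and take $\delta'>0$ so small that $g_{c,z}\in\Int N$ and \eqref{onX} hold for $c\in A$ and $|z|\leq\delta'$.

For $c\in\{c_0,c_1\}$, the quadratic-like maps $R_g$ with $g=g_{c,z}$ are all hybrid equivalent. So their Julia sets move holomorphically with $z$ \cite[Chapter II]{DH2}. These sets are locally connected continua. In each of the two, choose a path from $\alpha_g$ to $q_g$ at $z=0$, and follow it by the motion.

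We now assign to each $t\in\R/\Z$ a parameter $c(t)\in A$, and a point $x_t(z)$ in the Julia set of $R_g$ for $g=g_{c(t),z}$. The circle is divided into four consecutive \emph{sides}.
\begin{itemize}
\item On side I, $c(t)$ runs along $A$ from $c_1$ to $c_0$, and $x_t(z)=\alpha_g$.
\item On side II, $c(t)=c_0$, and $x_t(z)$ runs along the chosen path from $\alpha_g$ to $q_g$.
\item On side III, $c(t)$ runs along $A$ from $c_0$ to $c_1$, and $x_t(z)=q_g$.
\item On side IV, $c(t)=c_1$, and $x_t(z)$ runs along the chosen path from $q_g$ to $\alpha_g$.
\end{itemize}
The point $x_t(z)$ is continuous in $(t,z)$ and holomorphic in $z$.

A map $g\in N$ has $d-2$ critical points near $\nu$, counted with multiplicity. We call their images the \emph{secondary critical values} of $g$. They vary continuously with $g$ as an unordered collection. The maps $g_{c,z}$ have only one secondary critical value.

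\begin{proposition}[The Loops]\label{loops}
For every large $k$, there is a loop $\ell_k:\R/\Z\to\cC_d\cap\Int N$ of the form $\ell_k(t)=g_{c(t),z_k(t)}$, such that the secondary critical value of $g=\ell_k(t)$ is
\[
h_g^{\circ k}\circ\iota_g\bigl(x_t(z_k(t))\bigr).
\]
Side II is mapped into $X$, and the rest of the circle is mapped into $\cT$.
\end{proposition}

\begin{proof}
In the coordinate of the family $P_{\lambda,z}$, we have to solve
\[
z-h_g^{\circ k}\circ\iota_g(x_t(z))=0,\qquad g=g_{c(t),z}.
\]
As $k\to\infty$, the left-hand side converges uniformly in $(t,z)$ to
\[
z-p_g=\frac{\lambda}{\lambda-1}\,z+O(z^2).
\]
For small $\delta'$, this function has a single simple zero in $\{|z|\leq\delta'\}$, at $0$. By Rouch\'e's theorem, the equation has a unique solution $z_k(t)$ for large $k$. It is continuous in $t$, and tends to $0$ uniformly as $k\to\infty$. Both critical orbits of $\ell_k(t)$ are bounded.

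By \eqref{onX}, the loop lies in $X$ exactly along side II. The rest of the circle is connected, so by Lemma \ref{channel} its image is either contained in $\cT$ or disjoint from it. On side IV, the loop converges to $g_{c_1,0}\in\cT$ as $k\to\infty$. So the first alternative holds for large $k$.
\end{proof}

Let $N_k$ be the compact set of all $g\in N$ whose secondary critical values all lie in $h_g^{\circ k}(Y)$. The next lemma allows us to draw a conclusion about the whole of $\cC_d$ from an argument in $N$.

\begin{lemma}[Confinement]\label{confine}
For every large $k$, we have $X\cap N_k\subset\Int N$.
\end{lemma}

\begin{proof}
Otherwise, a limit as $k\to\infty$ gives a map $g\in X\cap\partial N$ whose secondary critical values all equal $p_g$. Near $\nu$, the map $g$ restricts to a proper map of degree $d-1$ between disks, with a single critical value. By the Riemann--Hurwitz formula, it has a single critical point there. Hence $g$ is affinely conjugate to $P_{\lambda,0}$, with $\lambda=g'(p_g)$ close to $\lambda_0$. By \eqref{onX}, the analytic set $X$ meets this one-parameter family in a discrete set. So $\lambda=\lambda_0$ when $N$ is small. Only finitely many elements of $\cP_d$ are conjugate to $f_0$, and thus $g=f_0$. This contradicts $g\in\partial N$.
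\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec_proof}

There are two steps. We first show that a locally connected subset of $\cC_d$ must avoid the maps on distant walls $W_{1,n}$ for which a secondary critical value sits at the cut point of Lemma \ref{two_walls}. Once these maps are removed, the wall splits into two closed pieces, and the intersection number with one of them detects the loop $\ell_k$.

Choose $k_0$ such that Proposition \ref{loops} and Lemma \ref{confine} hold for $k\geq k_0$.

\begin{lemma}[Locally Connected Sets Avoid the Cut Point]\label{avoid}
Let $Z\subset\cC_d$ be compact and locally connected, and let $k\geq k_0$. For all large $n$, no map $g\in Z\cap W_{1,n}\cap N_k$ has $h_g^{\circ k}\circ\iota_g(b_g)$ as a secondary critical value.
\end{lemma}

\begin{proof}
Suppose that such maps $g_n$ exist for infinitely many $n$. By Lemmas \ref{channel} and \ref{confine}, a subsequence converges to some $f\in Z\cap X\cap\Int N$.

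Let $\cO$ be the open set of all $g\in\Int N$ with a secondary critical value in $h_g^{\circ k}\circ\iota_g(O)$. Since the points $b_{g_n}$ lie in the compact set $O'\subset O$, we have $f\in\cO$. By Lemma \ref{two_walls}(1), a map in $\cO\cap W_{3,j}$ would have an escaping critical value. So $\cO$ misses all the walls $W_{3,j}$.

Let $V\subset\cO$ be a connected neighborhood of $f$ in $Z$, and pick $g_n\in V$. By Lemma~\ref{walls}, $\psi_{3,j}(g_n)<0$ for some $j$. The set
\[
V\cap\{\psi_{3,j}<0\}=V\cap\{\psi_{3,j}\leq0\}
\]
is open and closed in $V$. It contains $g_n$ but not $f$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $N$ can be arbitrarily small, it suffices to show that the loops $\ell_k$, $k\geq k_0$, are linearly independent in $H_1(\cC_d;\Z)$. Suppose that a finite sum $\sum a_j\ell_j$ bounds a singular $2$-chain. Let $Z$ be the union of the images of these loops and of the simplices of the chain. It is a finite union of locally connected continua, so it is compact and locally connected.

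Fix an index $k$ occurring in the sum. We will construct a continuous map $\Theta:Z\to\R/\Z$ that has degree $\pm1$ on $\ell_k$, and degree $0$ on the other loops of the sum. Since the sum bounds in $Z$, this gives $a_k=0$.

Choose $n$ so large that
\begin{enumerate}
\item the conclusion of Lemma \ref{avoid} holds,
\item $W_{1,n}\cap N_k\subset\Int N$, and
\item $\psi:=\psi_{1,n}$ is negative on side IV of $\ell_k$.
\end{enumerate}
Here (2) is possible by Lemmas \ref{channel} and \ref{confine}, and (3) by Lemma \ref{walls}.

Let $E$ be the set of all $g\in Z\cap W_{1,n}$ such that the curve $h_g^{\circ k}(\Lambda_g)$ misses every secondary critical value, and has odd winding number about each of them. Then $E$ is open in $Z\cap W_{1,n}$, and $E\subset N_k$. It is also closed. Indeed, a limit point $g$ lies in $Z\cap W_{1,n}\cap N_k$. Its critical values lie in $K_g$, and the curve meets $K_g$ only at the point excluded by (1). So the curve misses the secondary critical values of $g$, and the winding numbers pass to the limit.

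The set $\cT\cap\Int N$ is open in $\cC_d$ and contains the compact set $E$. So there is an open neighborhood $V$ of $E$ in $Z$ with
\[
\overline V\subset\cT\cap\Int N,\qquad \overline V\cap W_{1,n}=E.
\]
Choose $\epsilon>0$ such that $|\psi|\geq\epsilon$ on the boundary of $V$ in $Z$. On $\overline V$, put
\[
\vartheta=\max\Bigl\{-\frac12,\ \min\Bigl\{\frac12,\ \frac{\psi}{2\epsilon}\Bigr\}\Bigr\}.
\]
Define $\Theta=\vartheta \bmod 1$ on $\overline V$, and $\Theta=1/2\bmod 1$ on the rest of $Z$. This map is continuous, and $\Theta^{-1}(0)=E$.

If $j\neq k$, then the secondary critical value of a map $g$ on $\ell_j$ lies in $h_g^{\circ j}(Y)$, which is disjoint from $h_g^{\circ k}(Y)$. So $\ell_j$ misses $E$, and $\Theta\circ\ell_j$ has degree $0$.

The loop $\ell_k$ meets $W_{1,n}$ only along sides I and III. By Lemma \ref{two_walls}(3) and Proposition~\ref{loops}, all its intersections with the wall along one of these sides belong to $E$, and none along the other side does. Call the former side $I$. Along $I$, the map $\Theta\circ\ell_k$ has a continuous lift to $[-1/2,1/2]$. This lift equals $\vartheta$ on $\overline V$. Off $\overline V$, it equals $-1/2$ where $\psi<0$, and $1/2$ elsewhere. It is negative at the end of $I$ where $c=c_1$, by (3). It equals $1/2$ near the end where $c=c_0$, by Lemma \ref{walls}(2). Along the rest of the circle, $\Theta\circ\ell_k$ omits the value $0$. Therefore $\Theta\circ\ell_k$ has degree $\pm1$, as required.
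\end{proof}

\begin{remark}
An affine automorphism of $f_0$ must fix both $\omega$ and $\nu$, so it is the identity. Hence $N$ embeds in the moduli space of affine conjugacy classes. The proof uses only the part of $Z$ that lies in $N$, so Theorem \ref{main} also holds for the connectedness locus in moduli space.
\end{remark}

\end{document}
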